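\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\numberwithin{equation}{section}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{hyp}[equation]{Hypothesis}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fL}{\mathfrak L}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\rbar}{\bar r}
\newcommand{\rhobar}{\bar\rho}
\newcommand{\WB}{W^{\mathrm{BDJ}}}
\newcommand{\Runiv}{R^{\mathrm{univ}}_a}
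\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}

\begin{document}
\title[Multiplicities of Serre weights]{Multiplicities in the Buzzard--Diamond--Jarvis conjecture for unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an odd unramified prime $p$, we compute the multiplicity of every Serre weight in the mod $p$ automorphic forms of minimal level on a rank two unitary group, with no genericity hypothesis. We also determine exactly when the weight part of Serre's conjecture holds modulo powers of $p$. For arbitrary ramification we give a local formula for the multiplicity of every weight with no Steinberg factor. The proofs identify a patched module with the sections of a square root of the dualising sheaf on a moduli space of Kisin modules.
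\end{abstract}
\maketitle

\section{Introduction}

Fix a prime $p>2$. The weight part of Serre's conjecture asks in which weights a modular mod $p$ Galois representation occurs. One may also ask how many times it occurs in each. The two answers together describe the socle, for a maximal compact subgroup at $p$, of the representation that the Galois representation cuts out in mod $p$ automorphic forms. Both should therefore be local at $p$, if there is to be a mod $p$ Langlands correspondence. We work in the following setting.

\begin{hyp}\label{hyp}
The field $F$ is imaginary CM, $\zeta_p\notin F$, and the maximal totally real subfield $F^+$ has even degree. The extension $F/F^+$ is unramified at every finite place and split above $p$. The representation $\rbar\colon G_F\to\GL_2(\overline\F_p)$ is irreducible and modular, it has split ramification, and $\rbar(G_{F(\zeta_p)})$ is adequate.
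\end{hyp}

When $p$ is unramified in $F$, the main theorem of Gee, Liu and Savitt \cite{GLS14}, which builds on \cite{BLGG}, says that $\rbar$ is modular of weight $a$ exactly when $a$ lies in the set $\WB(\rbar)$ of \cite{BDJ}. Under the same hypotheses we compute the dimension $m(\rbar,a)$ of the $\rbar$-eigenspace in weight $a$ and minimal level. Here Hecke operators at $p$ are not used; see Section~\ref{sec:global} for the definition.

The answer depends on some patterns in the weight. Let $K/\Q_p$ be unramified of degree $f$, and index its embeddings by $\Z/f$ so that the fundamental characters satisfy $\omega_{i+1}^p=\omega_i$. For a Serre weight $a=(a_{i,1},a_{i,2})_i$ put $r_i=a_{i,1}-a_{i,2}+1\in[1,p]$. A \emph{string of length} $s\ge1$ is a sequence of consecutive indices $(i,\dots,i+s)$ with
\[
(r_i,r_{i+1},\dots,r_{i+s-1},r_{i+s})=(1,p-1,\dots,p-1,p).
\]
Distinct strings are disjoint. A string is \emph{active} for $\rhobar\colon G_K\to\GL_2(\overline\F_p)$ if $\rhobar$ has a crystalline lift with Hodge--Tate weights $\{a_{i,2}+1,a_{i,2}+1\}$ at $i$, $\{a_{j,2},a_{j,2}\}$ at the other indices $j$ of the string, and $\{a_{j,1}+1,a_{j,2}\}$ elsewhere. Lemma~\ref{lem:active} turns this into an explicit condition on $\rhobar$.

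\begin{ithm}\label{thm:A}
Assume Hypothesis~\ref{hyp}, with $p$ unramified in $F$. For each place $v\mid p$ of $F^+$ choose a place $\tilde v\mid v$ of $F$. Then for every Serre weight $a$,
\[
m(\rbar,a)=\prod_{v\mid p}m(\rbar|_{G_{F_{\tilde v}}},a_{\tilde v}),
\]
where $m(\rhobar,a)=0$ if $a\notin\WB(\rhobar)$, and otherwise $m(\rhobar,a)$ is as follows.
\begin{enumerate}
\item If every $r_i$ is $p-1$ and $\rhobar|_{I_K}$ is scalar, then $m(\rhobar,a)$ is $f+1$ when $\rhobar$ is scalar, and $2$ when it is not.
\item In all other cases $m(\rhobar,a)$ is the product of the lengths of the active strings, an empty product being $1$.
\end{enumerate}
\end{ithm}

Thus a predicted weight in which no $r_i$ equals $p-1$ always has multiplicity one. At the other extreme, suppose that $(r_i)$ consists of $n$ copies of $(1,p-1,p-1,p-1,p)$. Then the multiplicity is $4^n$ for a suitable twist of any unramified $\rhobar$. Multiplicity one can also fail for irreducible $\rhobar$: the example of \cite[Rem.~10.2]{GLS14}, with $(r_i)=(1,p-1,p,b)$, has multiplicity two.

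Our second result concerns congruences modulo powers of $p$. Let $\Runiv$ be the universal ring for the conjugate self-dual deformations of $\rbar$ that are minimal away from $p$ and lie, above $p$, on the crystalline lifting rings of Hodge type $a$. Let $\TT_a$ be the corresponding Hecke algebra. The equality $\Runiv=\TT_a$ says that every such deformation, over any Artinian ring, is modular of weight $a$.

\begin{ithm}\label{thm:B}
In the situation of Theorem~\ref{thm:A}, let $a\in\WB(\rbar)$. The surjection $\Runiv\to\TT_a$ is an isomorphism if and only if case (1) of Theorem~\ref{thm:A} occurs at no place above $p$.
\end{ithm}

Both theorems come from a result which allows arbitrary ramification. To any $p$-adic field $K$ and any pair $(\rhobar,a)$ we attach a moduli space $Y$ of Kisin modules, projective over the crystalline lifting ring $R$ of Hodge type $a$. We call $(\rhobar,a)$ \emph{exceptional} if every $r_i$ is $p$ and, after twisting so that every $a_{i,2}$ is $0$, the representation $\rhobar$ is an extension of an unramified character by an unramified twist of the cyclotomic character.

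\begin{ithm}\label{thm:C}
Assume Hypothesis~\ref{hyp}. Suppose that $p$ is unramified in $F$, or that none of the pairs $(\rbar|_{G_{F_{\tilde v}}},a_{\tilde v})$ is exceptional. Then for each $v\mid p$ the dualising sheaf of $Y_v$ has a unique square root $\cL_v$ in $\mathrm{Pic}(Y_v)$, and
\[
m(\rbar,a)=\prod_{v\mid p}\dim\,\Gamma(Y_v,\cL_v)/\m_{R_v}\Gamma(Y_v,\cL_v).
\]
\end{ithm}

We have not found a closed formula for these local factors when $K$ is ramified, and we do not treat exceptional pairs when $p$ ramifies in $F$.

\subsection*{Remarks on related papers}
The set of weights was determined for ramified $p$ in \cite{GLS15}, and for quaternion algebras in \cite{GK}. Weight elimination for $p=2$ is in \cite{Wan}, and a version of the conjecture in rank three is proved in \cite{BLL}. These results say which weights occur. For generic representations at unramified primes, multiplicity one follows from Diamond's freeness argument \cite{Dia}; see \cite{EGS}. Over $\Q$, its failure for unramified representations with scalar Frobenius is due to Wiese \cite{Wie}, and Calegari and Geraghty \cite{CG} obtained the value two. Case (1) of Theorem~\ref{thm:A} is the counterpart of this for general $f$.

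The patterns in Theorem~\ref{thm:A} already appear in \cite[\S\S7--8]{GLS14}. Kansal and Savoie \cite{KS} showed, for $p>3$, that they govern the singularities of the components of the Emerton--Gee stack. They drew consequences for the sheaves predicted in \cite{EGH}. For the related loci of irregular weight, see \cite{KLS}. For $K=\Q_p$, crystalline lifting rings which are not Cohen--Macaulay, and their effect on $R=\TT$ theorems, are studied in \cite{HP}.

\subsection*{Discussion of the proofs}
Manning \cite{Man} computed multiplicities at primes away from $p$ by observing that a patched module is self-dual, so that its divisor class is half the canonical class. We apply his idea at $p$. The required class group is computed on $Y$, which is smooth over the coefficient ring for non-exceptional pairs. Its construction follows Kisin and Bartlett \cite{Bar20,Bar23}, who proved smoothness under a cyclotomic-freeness hypothesis. We give a direct proof in rank two which does not need that hypothesis. It matters that we work in mixed characteristic: the map $Y\to\Spec R$ contracts no divisor, although its special fibre can.

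For unramified $K$, each active string of length $s$ contributes a projective line to the closed fibre of $Y$. Its conormal bundle is $\cO(2)^{\oplus s}$ plus a trivial bundle. The square root of the dualising sheaf therefore has degree $s-1$ on this line, and has $s$ sections there.

\subsection*{Outline of the paper}
Section~\ref{sec:defs} contains the definitions. We construct $Y$ in Section~\ref{sec:Y} and compute with it for unramified $K$ in Section~\ref{sec:unr}. Section~\ref{sec:patch} describes the patched module and proves the three theorems.

\subsection*{Notation and conventions}
Our conventions are those of \cite{GLS14}. In particular the cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$, and Kisin modules are contravariant. The coefficient ring $\cO$ is the ring of integers of a large finite extension of $\Q_p$, with uniformiser $\varpi$ and residue field $\F$. When $p$ is unramified in $F$ we take $\cO=W(\F)$. We make unramified extensions of $\cO$ without comment, and so treat closed points as $\F$-rational.

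\section{Serre weights and their multiplicities}\label{sec:defs}

\subsection{Local definitions}
Let $K/\Q_p$ have degree $d=ef$, residue field $k$ and ramification index $e$. Label its embeddings $\kappa_{ij}$, for $i\in\Z/f$ and $0\le j<e$, so that $\kappa_{ij}$ lifts the $i$th embedding of $k$. The irreducible representation $F_a$ attached to a Serre weight $a$ is the reduction of
\[
W_a=\bigotimes_i\bigl(\det{}^{a_{i,2}}\otimes\Sym^{r_i-1}\cO^2\bigr)\circ\kappa_{i0}.
\]
\emph{Hodge type $a$} means Hodge--Tate weights $\{a_{i,1}+1,a_{i,2}\}$ at $\kappa_{i0}$ and $\{1,0\}$ at the other embeddings. Let $R$ be the reduced $\cO$-flat quotient of the lifting ring of $\rhobar\colon G_K\to\GL_2(\F)$ which parametrises crystalline lifts of Hodge type $a$. The ring $R[1/p]$ is regular and equidimensional of dimension $4+d$ \cite{Kis08}. For unramified $K$ we have $R\ne0$ if and only if $a\in\WB(\rhobar)$, by \cite[\S2.1, Thm.~2.12]{GLS14}. In local arguments we twist so that $a_{i,2}=0$ for all $i$.

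\subsection{Global definitions}\label{sec:global}
Assume Hypothesis~\ref{hyp}. Let $G/F^+$ be the rank two unitary group of \cite[\S2.1]{BLGG}, which is compact at infinity and quasi-split at all finite places. At a split place $v$ we identify $G(F_v^+)$ with $\GL_2(F_{\tilde v})$.

We choose a level $U=\prod U_v$ and a finite free $\cO$-module $\lambda=\bigotimes_{v\nmid p}\lambda_v$ with a smooth action of $U$. Except at the following places, $U_v$ is hyperspecial and $\lambda_v$ is trivial.

Suppose that $v\nmid p$ and that $\rbar$ is ramified at $\tilde v$. The minimal lifts of $\rbar|_{G_{F_{\tilde v}}}$ are parametrised by a power series ring over $\cO$ \cite[\S2.4.4]{CHT}. Let $\pi_v$ be the representation attached to one of them, normalised as in local-global compatibility.
\begin{itemize}
\item If $\pi_v$ is a principal series, induced from characters which restrict to $\eta_1,\eta_2$ on the units, let $c$ be the conductor of $\eta_2/\eta_1$. Take $U_v=U_0(\tilde v^c)$ and $\lambda_v^\vee(g)=\eta_1(\det g)(\eta_2/\eta_1)(g_{22})$. If $\pi_v$ is special, do the same with $\eta_1=\eta_2$ and $c=1$.
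\item If $\pi_v$ is supercuspidal, take $U_v=\GL_2(\cO_{F_{\tilde v}})$ and let $\lambda_v^\vee$ be a lattice in the type of $\pi_v$ \cite{Hen}. Its reduction is irreducible \cite[Ch.~III]{Vig}.
\end{itemize}
A generic representation whose parameter lifts $\rbar|_{G_{F_{\tilde v}}}$ contains $\lambda_v^\vee$ once if the lift is minimal, and does not contain it otherwise. Minimal lifts exist over $W(\F)$, so for large $\F$ these modules are defined over $W(\F)$.

We need the finite groups $\Gamma_g=G(F^+)\cap gUg^{-1}$ to have order prime to $p$. This is automatic if $[F(\zeta_p):F]>2$. Otherwise, as $\rbar$ is not induced from $F(\zeta_p)$, there is a split place $v_1$ at which $\rbar$ is unramified, $\mathbf Nv_1\equiv-1\pmod p$, and Frobenius has non-zero trace. All lifts at $v_1$ are unramified. Take $U_{v_1}$ to be the group of matrices which are upper unipotent modulo $\tilde v_1$, and $\lambda_{v_1}$ a non-trivial character of $g_{12}\bmod\tilde v_1$. Again $\lambda_{v_1}^\vee$ occurs once in each unramified principal series.

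For an $\cO$-module $W$ with an action of $U_p$, let $S(W)$ be the space of functions $\phi\colon G(F^+)\backslash G(\mathbb A_{F^+}^\infty)\to W\otimes\lambda$ with $\phi(gu)=u^{-1}\phi(g)$ for $u\in U$. Let $\m$ be the maximal ideal attached to $\rbar$ in the Hecke algebra at the split places prime to $p$ other than those just considered. Writing $F_a$ and $W_a$ also for their tensor products over $v\mid p$, we put
\[
m(\rbar,a)=\dim_\F S(F_a)[\m].
\]
The algebra $\TT_a$ is the image of the Hecke algebra in $\End S(W_a)_\m$. The ring $\Runiv$ is defined as in \cite[\S2.3]{CHT}, using the rings $R_v$ above $p$ and the minimal conditions elsewhere.

\section{A moduli space of Kisin modules}\label{sec:Y}

In this section $K$ is arbitrary and $R\neq0$. Fix a uniformiser $\pi$, with minimal polynomial $E(u)$ over $W(k)$, and compatible $p$-power roots of $\pi$. Let $G_\infty\subset G_K$ be the subgroup fixing them. Put $\pi_{ij}=\kappa_{ij}(\pi)$ and $h_i=r_i+e-1$.

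\subsection{The construction}
For a lift $\rho_A$ of $\rhobar|_{G_\infty}$, let $M_A=\bigoplus_iM_{A,i}$ be its \'etale $\varphi$-module, and write $M=M_\F$. If $\Lambda$ is a lattice in $M_{A,i-1}$, then $\varphi^*\Lambda$ denotes the lattice in $M_{A,i}$ spanned by $\varphi(\Lambda)$.

By \cite[\S1]{Kis08}, the Kisin lattices $\fM\subset M_A$ of height at most $p$ form a projective $R$-scheme with generic fibre $\Spec R[1/p]$. The quotient $\fM_i/\varphi^*\fM_{i-1}$ is a vector bundle on it. At a closed point of the generic fibre, with residue field $L$, this quotient is
\[
L[u]/(u-\pi_{i0})^{r_i}\oplus\bigoplus_{j\ge1}L[u]/(u-\pi_{ij}).
\]
Adding these summands in order gives, over the generic fibre, a chain
\[
\varphi^*\fM_{i-1}\subset\fM_{i,0}\subset\dots\subset\fM_{i,e-1}=\fM_i .
\]
The image of $E(u)^{r_i}\fM_i$ in $\varphi^*\fM_{i-1}/(u-\pi_{i0})$ is a line, the \emph{Hodge line}. The chains and the Hodge lines define a section of a product of flag bundles. We define $Y$ to be its closure. Thus $Y$ is reduced, flat over $\cO$ and projective over $R$, and $Y[1/p]=\Spec R[1/p]$. Write $Y_\F=Y\otimes_\cO\F$ for its special fibre and $Y_0=Y\otimes_R\F$ for its closed fibre.

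The complete local rings of $Y$ are reduced and $\cO$-flat. By Chevalley's lemma, each of their Artinian quotients is a quotient of a reduced quotient $B$ which is finite and flat over $\cO$. Over such a $B$, the module $\fM$ is the Kisin module of a crystalline lattice. Put $\mu=[\underline\zeta]-1\in A_{\inf}$, where $\underline\zeta$ generates $\Z_p(1)$. By \cite[Cor.~4.10]{GLS14}, in the form given in \cite[\S2.1]{Bar20},
\begin{equation}\label{eq:cris}
(g-1)\fM\subset u\varphi^{-1}(\mu)A_{\inf}\otimes\fM\qquad(g\in G_K).
\end{equation}
So \eqref{eq:cris} holds at all Artinian points of $Y$ over its closed points.

\begin{defn}
Let $A$ be an $\F$-algebra. A \emph{model} of $M_A$ is a system of lattices $\fM_{i,0}\subset\dots\subset\fM_{i,e-1}=\fM_i\subset\fP_i$ in $M_{A,i}$, whose successive quotients are invertible $A$-modules killed by $u$, such that
\begin{equation}\label{eq:model}
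\fM_{i,0}=\varphi^*\fM_{i-1}+u^{p-r_i}\varphi^*\fP_{i-1}.
\end{equation}
A model over a local Artinian ring is \emph{ordinary} if $\varphi$ is not nilpotent on $\fM/u\fM$.
\end{defn}

The models of $M$ form a projective $\F$-scheme $\cK$. It lies in the flag bundle used above, with $\fP_{i-1}$ recording the Hodge line. The next result is a version in families of the structure theorems of \cite{GLS14,GLS15}.

\begin{prop}\label{prop:shape}
Every Artinian point of $Y_\F$ over a closed point is a model. In particular $Y_0\subset\cK$.
\end{prop}

\begin{proof}
We work over a finite flat $B$ as above. Only \eqref{eq:model} needs proof. Put $r=r_i$, $\xi=u-\pi_{i0}$ and $\mathbf A=A_{\inf}\otimes_{W(k),\kappa_{i0}}B$. Then $\xi$ is a non-zero divisor, and $\mathbf A/\xi=\cO_{\mathbb C_p}\otimes_{\cO_K}B$ is faithfully flat over $B$. Choose $\tau\in G_K$ with $\tau(u)=[\underline\zeta]u$. As $\mu$ is a unit multiple of $\varphi^{-1}(\mu)E(u)$, we have $u\mu=\nu\xi$, where $\nu$ is topologically nilpotent and is invertible in $(\mathbf A/\xi)[1/p]$. Note that $\tau\xi=(1+\nu)\xi$.

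Choose a basis $x,x'$ of $\fM_{i-1}$ such that the Hodge line is spanned by $\varphi x+g_0\varphi x'$ with $g_0\in B$. The image of $E(u)^r\fM_i[1/p]$ in $\varphi^*\fM_{i-1}[1/p]/\xi^r$ is spanned by a vector
\[
z=\varphi x+g\,\varphi x',\qquad g=\sum_{n<r}g_n\xi^n,\quad g_n\in B[1/p].
\]
Its $\mathbf A[1/p]$-span is stable under $\tau$. By \eqref{eq:cris}, $\tau$ fixes $\varphi x$ and $\varphi x'$ modulo $u^p\mu$. Hence $\tau g-g\equiv u^p\mu\,Q(g,\tau g)\pmod{\xi^r}$ for a polynomial $Q$ over $\mathbf A$. Cancelling $\nu\xi$ gives
\begin{equation}\label{eq:ode}
\sum_{n=1}^{r-1}[n]\,g_n\xi^{n-1}\equiv u^{p-1}Q(g,\tau g)\pmod{\xi^{r-1}\mathbf A[1/p]},
\end{equation}
where $[n]=\sum_{m<n}(1+\nu)^m$ is a unit of $\mathbf A$, because $n<p$.

Modulo $\xi^n$, the right side of \eqref{eq:ode} involves only $g_0,\dots,g_{n-1}$. By induction every $g_n$ lies in $B$, and \eqref{eq:ode} holds in $\mathbf A/\xi^{r-1}$. Modulo $\varpi$ we have $\xi=u$, and the right side vanishes since $r\le p$. Thus $g\equiv g_0\pmod\varpi$.

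The free $\cO[[u]]$-modules $\fM_{i,0}$ and $\varphi^*\fM_{i-1}+B[[u]]\xi^{-r}z$ agree after inverting $p$ and after inverting $\xi$, so they are equal. Reducing modulo $\varpi$ gives \eqref{eq:model}, with $\fP_{i-1}$ spanned by $u^{-1}(x+g_0x')$ and $x'$.
\end{proof}

The trace of $\varphi^f$ on $\fM_0/u$ is a function on $Y$, so the ordinary points form a union of connected components of $Y_0$. A lift which specialises to an ordinary point has a unit Frobenius eigenvalue, and hence an unramified quotient. In particular, if every $r_i$ is $p$ and $Y_0$ has an ordinary point, then $(\rhobar,a)$ is exceptional.

\subsection{Smoothness}

\begin{lem}\label{lem:ff}
Let $\rho,\rho'$ be representations of $G_K$ over a finite local $\F$-algebra $A$ which agree on $G_\infty$. Let $\fM,\fM'\subset M_A$ be lattices satisfying \eqref{eq:cris} for $\rho,\rho'$ respectively. Suppose that $u^{h_i}\fM_i\subset\varphi^*\fM_{i-1}\subset\fM_i$, and likewise for $\fM'$. If some $r_i<p$, or if both lattices come from non-ordinary models, then $\rho=\rho'$.
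\end{lem}

\begin{proof}
Both representations act on $\Hom_{\varphi,k((u))}(M_A,\mathbb C_p^\flat)$. Normalise the valuation so that $u$ has valuation $1$. Then $u\varphi^{-1}(\mu)$ has valuation $v^*=1+e/(p-1)$. Take $\phi$ in this space and $g\in G_K$, and put $\delta=\rho(g)\phi-\rho'(g)\phi$. By \eqref{eq:cris}, both terms agree with $g\circ\phi$ on $\fN=\fM\cap\fM'$ up to valuation $v^*$.

Suppose that $\delta\neq0$, and let $v_i\ge v^*$ be the least valuation on $\delta(\fN_i)$. As $\varphi$ is flat, $u^{h_i}\fN_i\subset\varphi^*\fN_{i-1}$. So $h_i+v_i\ge pv_{i-1}$, that is,
\[
v_i-v^*\ge p(v_{i-1}-v^*)+p-r_i .
\]
This forces $r_i=p$ and $v_i=v^*$ for all $i$. On a non-ordinary model, the matrix of $\varphi^n$ is then divisible by $u$ for large $n$, and its determinant is a unit times $u^H$, where $H=(p^n-1)v^*$. Hence $u^{H-1}\fN\subset(\varphi^n)^*\fN$. This gives $H-1+v^*\ge p^nv^*$, which is false.
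\end{proof}

For $y\in Y_0(\F)$, let $D_y$ be the functor on Artinian local $\F$-algebras which classifies a lift of $\rhobar|_{G_\infty}$ together with a model lifting $y$. It commutes with fibre products.

\begin{prop}\label{prop:smooth}
Suppose that $(\rhobar,a)$ is not exceptional, or that $y$ is not ordinary. Then $\widehat\cO_{Y,y}$ is a power series ring over $\cO$, its reduction represents $D_y$, and $Y_0=\cK$ near $y$.
\end{prop}

\begin{proof}
Fix bases of the $\fM_{i,0}$. To give a model, together with its \'etale $\varphi$-module, is then to give for each $i$ a sequence of $e$ lines, which builds the chain up to $\fP_i$, and an isomorphism between the two sides of \eqref{eq:model}. The first order deformations of these data form an extension $Z$ of $\F^d$ by $\mathfrak g=\bigoplus_i\End(\fM_{i,0})$. Change of basis gives a map $\mathfrak g\to Z$. For large $N$ it restricts to the automorphism $1-\varphi$ of $u^N\mathfrak g$. So the dimension of its cokernel exceeds that of its kernel by $d$. Allowing for the framing, the tangent space of $D_y$ has dimension $4+d$.

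By Lemma~\ref{lem:ff}, the map $\Spf\widehat\cO_{Y_\F,y}\to D_y$ is injective on tangent spaces. Its source has dimension $4+d$. The source is therefore formally smooth, and the map is an isomorphism. The first claim follows by flatness. Finally, by the same lemma, a point of $D_y$ with constant $G_\infty$-representation has constant $G_K$-representation. This is the last claim.
\end{proof}

\subsection{The closed fibre}
For Barsotti--Tate representations, stratifications like the following one were studied in \cite{Ima}.

\begin{prop}\label{prop:paving}
If $(\rhobar,a)$ is not exceptional, then $Y_{0,\overline\F}$ is paved by affine spaces. In particular it has no non-trivial \'etale double cover.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:smooth}, $Y_0$ is open and closed in $\cK$, so it suffices to pave $\cK$ over $\overline\F$. Given a basis $x,x'$, each lattice is uniquely of the form
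\[
\Lambda(m,n,b)=\langle u^mx,\ bx+u^nx'\rangle,\qquad b\in\overline\F((u))/u^m\overline\F[[u]].
\]
We have $\Lambda(m,n,b)\subset\Lambda(m',n',b')$ exactly when $m\ge m'$, $n\ge n'$ and $b\equiv u^{n-n'}b'\pmod{u^{m'}}$.

If $\rhobar$ is reducible, choose bases in which $\varphi$ is upper triangular. Stratify $\cK$ by fixing $(m,n)$ for every lattice of the model. The map $\varphi^*$ is affine-linear in $b$. The conditions on a model, including \eqref{eq:model}, are inclusions with prescribed colengths. So each non-empty stratum is cut out by affine-linear equations, and is an affine space. The integers $m$ are semicontinuous, so the strata form a paving.

If $\rhobar$ is irreducible, it is induced from the unramified quadratic extension, and we may choose bases in which $\varphi$ is monomial. Then $\varphi^*$ maps the standard apartment in the Bruhat--Tits tree of $M_{i-1}$ to that of $M_i$, multiplying distances by $p$. There is a unique system of real points $o_i$ on these apartments with $\varphi^*o_{i-1}=o_i$. No $o_i$ is a vertex, since otherwise $\varphi^f$ would be a power of $u$ times a constant matrix, and $M$ would be reducible.

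Thus $o_i$ cuts the tree into two halves, and $\varphi^*$ carries each half into a half. On each half use the coordinates $(m,n,b)$, taking for $x$ the basis vector whose end lies in the other half. The lattices in one half with given $(m,n)$ form an orbit of the Iwahori subgroup fixing $o_i$, and $b$ ranges over a linear space. Stratify $\cK$ by these orbits. Inclusions within a half are linear conditions as before. The relative position of two lattices in opposite halves depends only on their orbits. So the strata are again affine spaces.
\end{proof}

We also need the following consequence of smoothness. The argument is that of \cite{Bar20}.

\begin{lem}\label{lem:pd}
Every crystalline $\rho$ of Hodge type $a$ is potentially diagonalisable.
\end{lem}

\begin{proof}
The property is insensitive to restriction and to the choice of lattice \cite[\S1.4]{BLGGT}. After an unramified quadratic extension of $K$ and a change of lattice, we may assume that $\rhobar$ is a sum of two characters. If $\rho$ specialises to an ordinary point, it is reducible and we are done.

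Otherwise, the component of $Y_0$ containing its specialisation is a component of $\cK$. The diagonal torus acts on this projective scheme, and so has a fixed point $y$. The model $y$ is a direct sum, and each step in its chains occurs in one of the two summands. This distributes the non-zero Hodge--Tate weights between the two characters, and $y$ is the specialisation of a sum $\psi_1\oplus\psi_2$ of crystalline lifts with those weights. The connected component of $Y$ through $y$ is regular, hence irreducible. It contains both $\rho$ and $\psi_1\oplus\psi_2$.
\end{proof}

\section{The unramified case}\label{sec:unr}

Now let $K$ be unramified, $\cO=W(\F)$ and $R\ne0$. A model consists of lattices $\fM_i\subset\fP_i$ satisfying \eqref{eq:model}. We say that $(\rhobar,a)$ is \emph{cyclic} if every $r_i$ is $p-1$ and $\rhobar$ is unramified. Because $a_{i,2}=0$, this is case (1) of Theorem~\ref{thm:A}: by \cite[Cor.~7.11]{GLS14} a scalar inertial action is given by $\prod_{i\in J}\omega_i^{p-1}=\prod_{i\notin J}\omega_i^{p-1}$, and this forces $J$ to be empty or everything.

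\subsection{Folding}
Put $\fL_i=u^{-1}\varphi^*\fM_{i-1}$ if $r_i=1$, and $\fL_i=\varphi^*\fP_{i-1}$ if $r_i=p-1$. In both cases $\fL_i$ contains $\fM_i$ with colength one. A model \emph{folds at $i$} if $r_i\in\{1,p-1\}$ and $\fP_i=\fL_i$. It \emph{folds along} a string $(i,\dots,i+s)$ if it folds at $i,\dots,i+s-1$.

In the latter case Frobenius identifies $\fM_{i-1}/u,\ \fP_i/u,\dots,\fP_{i+s-1}/u$ with a single space $V$. The lines $u\fP_{i-1}/u\fM_{i-1}$ and $\fM_j/u\fP_j$, for $i\le j<i+s$, correspond to a single line $\ell\subset V$. Since $\fM_{i+s}=\varphi^*\fP_{i+s-1}$ does not involve $\ell$, we may replace $\ell$ by any other line and obtain another model. This works over any base, and independently for different strings.

\begin{prop}\label{prop:fibre}
\begin{enumerate}
\item Suppose that $(\rhobar,a)$ is not cyclic. Then all models of $M$ fold along the same strings. If there are $\delta$ of these, then $Y_0=\cK=(\PP^1)^\delta$.
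\item Suppose that $(\rhobar,a)$ is cyclic. Then $Y_0=\cK$ is the scheme of lines in $V=\fP_0/u$ stable under $\varphi^f$. It is $\PP^1$ if $\rhobar$ is scalar, and is finite of length two otherwise.
\end{enumerate}
\end{prop}

\begin{proof}
Consider two models. The determinants of $\fM_i$ and $\fM_i'$ agree, so these lattices lie at an even distance $2n_i$ in the tree, and are equal if $n_i=0$. The map $\varphi^*$ multiplies distances by $p$. Equation~\eqref{eq:model} says that $\fM_i$ lies on the path from $\varphi^*\fM_{i-1}$ to $\varphi^*\fP_{i-1}$, at distance $r_i$ from its start. Hence $n_i\ge pn_{i-1}-r_i$. As $p>2$, it follows that every $n_i\le1$.

If $n_{i-1}=0$, then either $\fP_{i-1}=\fP'_{i-1}$ and $n_i=0$, or $n_i=r_i$. If $n_{i-1}=1$, then $\fP_{i-1}$ and $\fP'_{i-1}$ are both the midpoint of $\fM_{i-1}$ and $\fM'_{i-1}$, as otherwise $n_i\ge p$. In that case $n_i=p-r_i$. Whenever $n_i=1$, the midpoint of $\fM_i$ and $\fM_i'$ is $\fL_i$. So there are two possibilities. The models may differ by moving $\ell$ on some strings along which both fold. Or every $r_i$ is $p-1$, both fold at every index, and $\fP=\fP'$.

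Next consider a tangent vector to $\cK$. It is given by elements $X_i\in\End(M_i)$, taken modulo the stabiliser of $\fM_i$ and $\fP_i$, with $X_i-\varphi(X_{i-1})\in\End(\fM_i)$. Write $\fM_{i-1}=\langle x,x'\rangle$ and $\fP_{i-1}=\langle u^{-1}x,x'\rangle$, so that $\fM_i=\langle u^{-r_i}\varphi x,\varphi x'\rangle$. In these bases
\[
X_{i-1}=\begin{pmatrix}\alpha&\beta\\ \gamma&\alpha'\end{pmatrix},\qquad
\varphi(X_{i-1})=\begin{pmatrix}\varphi\alpha&u^{r_i}\varphi\beta\\ u^{-r_i}\varphi\gamma&\varphi\alpha'\end{pmatrix}.
\]
The pole orders $n_i$ of the $X_i$ satisfy $n_i\ge pn_{i-1}-r_i$, so again $n_i\le1$. A non-zero $X_{i-1}$ is therefore of one of two kinds:
\begin{itemize}
\item it is given by a constant $\gamma$, and $r_i=1$; or
\item it is given by a simple pole of $\beta$, with image $\fP_{i-1}/\fM_{i-1}$, and $r_i\ge p-1$.
\end{itemize}
If $X_{i-1}\ne0$ and $r_i\ne p$, then $X_i$ has a pole with image $\fL_i/\fM_i$. So it is of the second kind, and the model folds at $i$. Otherwise $X_i$ has no pole. Thus each folded string contributes one tangent direction. There are no others, unless every $r_i$ is $p-1$ and the model folds everywhere.

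When every $r_i$ is $p-1$, a model which folds everywhere is a lattice $\fP=\varphi^*\fP$ together with a $\varphi^f$-stable line in $\fP_0/u$. Such a lattice exists exactly when $\rhobar|_{G_\infty}$ is unramified. This is equivalent to $\rhobar$ being unramified, because $K^{\mathrm{ur}}(\pi^{1/p^\infty})/K^{\mathrm{ur}}$ has no non-trivial Galois subextension. In case (1) we conclude that the closed immersion $(\PP^1)^\delta\to\cK$ is bijective on points and on tangent spaces, so it is an isomorphism. In case (2), $\fP$ is unique and has no deformations, which describes $\cK$.

Finally, $Y_0$ is non-empty. It is open and closed in $\cK$ by Proposition~\ref{prop:smooth}, except possibly in the exceptional case, where $\cK$ is a point. If $\cK$ is disconnected, its two points are reductions of sums of crystalline characters. So $Y_0=\cK$.
\end{proof}

For reducible $\rhobar$, by \cite[Thm.~7.9]{GLS14} the reduction of the Kisin module of any lift of Hodge type $a$ has the form
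\[
\varphi(e_{j-1})=b_ju^{r_j-t_j}e_j,\qquad\varphi(f_{j-1})=b'_ju^{t_j}f_j+x_je_j .
\]
Here $b_j,b_j'\in\F^\times$, and there is a set $J\subset\Z/f$ such that $t_j=r_j$ for $j\in J$ and $t_j=x_j=0$ for $j\notin J$. Each $x_j$ is constant modulo $u^p$. For irreducible $\rhobar$, by \cite[Thm.~10.1]{GLS14} there is a set $J\subset\Z/2f$, mapping bijectively to $\Z/f$, such that $\rhobar$ is induced from a character which equals $\prod_{j\in J}\omega_j^{r_j}$ on inertia. In this case we lift strings to intervals in $\Z/2f$ and put $x_j=0$.

\begin{lem}\label{lem:active}
For a string $(i,\dots,i+s)$ the following are equivalent.
\begin{enumerate}
\item The string is active.
\item The models of $M$ fold along it.
\item Either $J$ meets it in $\{i\}$, or $J$ meets it in $\{i+1,\dots,i+s\}$ and $x_j(0)=0$ for all $j$ in this set.
\end{enumerate}
\end{lem}

\begin{proof}
To compare (2) and (3) we may pass to the unramified quadratic extension and assume that $\rhobar$ is reducible. The line $u\fP_{j-1}/u\fM_{j-1}$ is the kernel of $\varphi$ modulo $u$. It is spanned by $e_{j-1}$ if $j\notin J$, and by $f_{j-1}-b_j^{-1}x_j(0)e_{j-1}$ if $j\in J$. When $r_j=1$, the line $u\fL_j/u\fM_j$ is spanned by $e_j$ if $j\in J$ and by $f_j$ if not. When $r_j=p-1$ it is the other way round. The equivalence follows.

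Assume (1). By \cite[Thm.~4.22]{GLS14}, the Kisin module of the lift reduces to a lattice $\fM'$ with $\fM'_i=u^{-1}\varphi^*\fM'_{i-1}$ and $\fM'_j=\varphi^*\fM'_{j-1}$ for $i<j\le i+s$, which satisfies \eqref{eq:model} elsewhere. Put $\fP_j=\fM'_j$ for $i\le j<i+s$ and choose any $\ell$. This gives (2).

Assume (2) and (3). Suppose first that $\rhobar$ is irreducible. Since $\omega_{i+1}^{p-1}\cdots\omega_{i+s-1}^{p-1}\omega_{i+s}^p=\omega_i$, the two lifts of the string contribute $\omega_i\omega_{i+f}$ to the inducing character. The required lift is then induced from a crystalline character.

Suppose that $\rhobar$ is reducible. Reversing the construction above gives a lattice $\fM'$ of the irregular type. Multiplying the upper right entries by $t$ gives a representation $\rho_t$ over $\F[t]/t^2$, with lattices $\fM_t$ and $\fM'_t$. The first satisfies \eqref{eq:cris}. At $t=0$ the second is the reduction of a sum of crystalline characters with the irregular weights. The proof of Proposition~\ref{prop:smooth} applies to these weights: one omits $\fP_{j-1}$ for $j$ in the string, and replaces $d$ by $f-s-1$. So $\fM'_t$ is the reduction modulo $p$ of the Kisin module of a crystalline $\rho$ over $\cO[t]/(t^2-p)$ with the irregular weights. By Lemma~\ref{lem:ff}, $\rho\bmod p=\rho_t$. Conjugating $\rho$ so as to divide its upper right entry by $t$ gives a lift of $\rhobar$.
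\end{proof}

\subsection{The conormal bundle}
Suppose that $Y_0$ has positive dimension. Let $\cN$ be its normal bundle in $Y_\F$. It is a subbundle of $T\otimes\cO_{Y_0}$, where $T$ is the tangent space of $R/p$. Write $\mathfrak n\cong\cO(-2)$ and $\mathfrak b$ for the bundles on $\PP(V)$ whose fibres at $\ell$ are the nilpotent endomorphisms preserving $\ell$, and all endomorphisms preserving $\ell$.

\begin{prop}\label{prop:normal}
\begin{enumerate}
\item Suppose that $(\rhobar,a)$ is not cyclic, and let $s_1,\dots,s_\delta$ be the lengths of the active strings. Then $\cN^\vee$ is the sum of a trivial bundle and $\bigoplus_\alpha\mathrm{pr}_\alpha^*\cO(2)^{\oplus s_\alpha}$. The map $T^\vee\to H^0(\cN^\vee)$ is surjective.
\item Suppose that $(\rhobar,a)$ is cyclic and $\rhobar$ is scalar. Then $\cN=\mathfrak b\oplus\mathfrak n^{\oplus f}$. The image of $T^\vee$ in $H^0(\cN^\vee)$ is spanned by the matrix entries on the $f+1$ summands.
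\end{enumerate}
\end{prop}

\begin{proof}
In case (1), let $I$ be the set of indices of active strings other than their last indices. In case (2), let $I=\Z/f$. Define a \emph{partial model} by forgetting $\fM_j$ for $j\in I$, and forgetting $\fP_{i-1}$ when $i$ begins an active string. For $j\in I$, replace \eqref{eq:model} by the condition
\[
u\fL_j\subset\fP_j\subset u^{-1}\fL_j .
\]
Every model gives a partial model, and all points of $Y_0$ give the same one, say $y'$.

We claim that $y'$ has no non-zero first order deformation inside the constant module $M$. Argue as in Proposition~\ref{prop:fibre}, but for $j\in I$ measure the pole order $n_j$ against $\fP_j$. Let $j$ lie in $I$ or in an active string. If $n_{j-1}\ge1$, then $n_j=pn_{j-1}$. So every pole order is again at most one, and then $n_{j-1}=0$ for all such $j$. At the last index of an active string we have $\fM_j=\varphi^*\fP_{j-1}$, so $n_j=0$ there too. Elsewhere the earlier analysis is unchanged, and a non-zero deformation would require a further folded string. This proves the claim.

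Let $T'\subset T$ be the subspace of first order lifts to which $y'$ deforms. It contains all the fibres of $\cN$. By the claim the deformation is unique. Writing
\[
\fP_j=(1+tN_j/u)\fL_j\qquad\text{over }\F[t]/t^2
\]
therefore defines linear maps $N_j\colon T'\to\End(V)$ for $j\in I$. Here $V$ is the space attached to the string containing $j$, or to the whole cycle.

For a tangent vector to $Y_\F$, both $\fP_j$ and $\fL_j$ contain $\fM_j$ with colength one. So $N_j$ takes values in $\mathfrak n$, and we obtain a map $\cN\to\bigoplus_{j\in I}\mathfrak n$. It is surjective. Indeed, by Proposition~\ref{prop:smooth} every first order deformation of a model occurs in $Y_\F$. Composing $\varphi\colon\fM_{j-1}\to\fM_j$ with an automorphism of $\fM_j$ moves $\fL_j$ in any direction, and leaves the other $\fL_i$ unchanged.

In case (1), the kernel consists of the deformations which still fold along the active strings. In these we can move the lines $\ell$ without changing the \'etale $\varphi$-module. So the kernel has constant image in the space of first order lifts of $\rhobar|_{G_\infty}$. It injects into that space because $Y_0=\cK$. Hence it is a trivial bundle, equal to $T_0\otimes\cO_{Y_0}$ for a subspace $T_0\subset T'$. Thus $\cN\cong(T_0\otimes\cO_{Y_0})\oplus\bigoplus_j\mathfrak n$. Matrix entries span $H^0(\mathfrak n^\vee)$, and (1) follows.

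In case (2), take a basis $\mathbf e_0$ of the deformed $\fP_0$ lifting a basis on which $\varphi^f$ is a constant scalar $c$. Put $\mathbf e_j=\varphi(\mathbf e_{j-1})(1+tN_j/u)$, and write $\mathbf e_f\equiv c\,\mathbf e_0(1+tC)\pmod u$. This defines a linear map $C\colon T'\to\End(V)$, independent of the lift $\mathbf e_0$. It sends $\cN$ into $\mathfrak b$. Unramified deformations have all $N_j=0$ and realise every element of $\mathfrak b$. So $\cN\to\mathfrak b\oplus\mathfrak n^{\oplus f}$ is surjective, and both bundles have rank $f+3$. If $C$ and all $N_j$ vanish on an element of $T'$, the lift is constant on $G_\infty$. It is then constant on $G_K$, which is the normal closure of $G_\infty$. So the entries of $C$ and the $N_j$ span the dual of $T'$.
\end{proof}

\subsection{The exceptional case}

\begin{lem}\label{lem:exc}
If $(\rhobar,a)$ is exceptional, then $Y=\Spec R$. The ring $R$ is a power series ring over $\cO$ or over a complete local ring of $\cO[x,y,z]/(xy+pz)$.
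\end{lem}

\begin{proof}
There are no strings, so $Y_0$ is a reduced point and $Y=\Spec R$. Consider the lifts which are extensions of an unramified character by an unramified twist of $\varepsilon^p$. As $\bar\varepsilon$ is ramified, they are parametrised by a quotient $R'$ of the lifting ring.

Let $\Lambda=\cO[[x,x']]$ parametrise the two characters, and let $\chi$ be their ratio. If $\bar\chi\ne\bar\varepsilon$, then $R\Gamma(G_K,\Lambda(\chi))$ is a free module in degree one, and $R'$ is formally smooth. Otherwise it is a complex $\Lambda^{f+1}\to\Lambda$ in degrees $1,2$. By Tate duality its cokernel is the module of coinvariants of $\chi\varepsilon^{-1}$. Since $\varepsilon^{p-1}(I_K)=1+p\Z_p$, this is $\Lambda/(x,p)$ for a suitable coordinate $x$. So we may take the differential to be $(x,p,0,\dots,0)$, and $R'$ has the stated form.

In particular $R'$ is non-zero, reduced and flat. Its points in characteristic zero are crystalline, since the Hodge--Tate weights differ by $p>1$. So the unique point of $Y_0$ is ordinary. Every lift of Hodge type $a$ is then a point of $R'$, and $R=R'$.
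\end{proof}

\subsection{Sections of the square root}

\begin{prop}\label{prop:count}
Let $\cL$ be a line bundle on $Y$ with $\cL^2\cong\omega_Y$. Then $\Gamma(Y,\cL)\otimes_R\F$ has dimension $m(\rhobar,a)$, as defined in Theorem~\ref{thm:A}. The ring $R$ is Cohen--Macaulay if $(\rhobar,a)$ is not cyclic, and is not normal if $(\rhobar,a)$ is cyclic.
\end{prop}

\begin{proof}
If $Y_0$ is a reduced point, then $Y=\Spec R$ and we use Proposition~\ref{prop:smooth} or Lemma~\ref{lem:exc}. If $Y_0$ has length two, then $Y$ is finite and birational over $R$, and $\cL$ is trivial. So $\Gamma(Y,\cL)$ needs two generators, and $R$ is not normal.

Now let $Y_0$ have positive dimension, and let $\mathcal I=\m_R\cO_{Y_\F}$. Let $\cG$ be a line bundle on $Y$ whose degrees on $Y_0$ are non-negative. By Proposition~\ref{prop:normal}, each $\Sym^n\cN^\vee\otimes\cG$ is a sum of line bundles of non-negative degrees, so it has no higher cohomology. The theorem on formal functions gives
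\[
H^{>0}(Y,\cG)=0,\qquad\Gamma(Y,\cG)/p=\Gamma(Y_\F,\cG).
\]
It also shows that the filtration of $\Gamma(Y_\F,\cG)$ by the $\Gamma(Y_\F,\mathcal I^n\cG)$ defines the $\m_R$-adic topology, and has graded pieces $H^0(\Sym^n\cN^\vee\otimes\cG)$. Consider the maps
\[
T^\vee\otimes H^0(\Sym^n\cN^\vee\otimes\cG)\longrightarrow H^0(\Sym^{n+1}\cN^\vee\otimes\cG).
\]
In the non-cyclic case they are surjective by Proposition~\ref{prop:normal}(1). In the scalar cyclic case they are surjective if $\deg\cG\ge1$, because the kernel of $\End(V)^\vee\otimes\cO\to\mathfrak b^\vee$ is $\cO(-2)$. When they are surjective, $\Gamma(Y,\cG)\otimes_R\F=H^0(Y_0,\cG)$.

By adjunction, $\omega_Y|_{Y_0}=\omega_{Y_0}\otimes\det\cN^\vee$. In the non-cyclic case $\cL$ therefore has degrees $(s_\alpha-1)_\alpha$, and $h^0(Y_0,\cL)=\prod s_\alpha$. In the scalar cyclic case $\cL$ has degree $f$, and $h^0(Y_0,\cL)=f+1$.

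In the non-cyclic case, taking $\cG=\cO_Y$ gives $R\Gamma(Y,\cO_Y)=R$. By Grothendieck duality, $R\Gamma(Y,\omega_Y)$ is a dualising complex for $R$. It is concentrated in one degree, so $R$ is Cohen--Macaulay. In the scalar cyclic case, normality would give $R=\Gamma(Y,\cO_Y)$, and $T^\vee\to H^0(\cN^\vee)$ would be surjective. But $H^0(\mathfrak b^\vee)$ has dimension five, and there are only four matrix entries.
\end{proof}

\section{The patched module}\label{sec:patch}

Assume the hypotheses of Theorem~\ref{thm:C}. If some $R_v$ is zero, then $m(\rbar,a)=0$ by local-global compatibility, and there is nothing to prove. So we assume that every $R_v$ is non-zero.

\subsection{Self-duality}
We use Taylor--Wiles--Kisin patching for adequate image \cite{Tho}, in the functorial form of \cite[\S4]{GK}. It provides a power series ring $S_\infty$ over $\cO$, with augmentation ideal $\fa$, and an $S_\infty$-algebra $R^\square_\infty$. The latter is a power series ring over the completed tensor product of the unrestricted lifting rings above $p$, since our conditions away from $p$ are formally smooth. It also provides an exact functor $W\mapsto M_\infty(W)$ to finite $R_\infty^\square$-modules. If $W$ is free over $\cO$, then $M_\infty(W)$ is finite free over $S_\infty$, and $M_\infty(W)/\fa=S(W)_\m$.

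Suppose that $W$ is a lattice in the locally algebraic type attached to potentially crystalline conditions above $p$. Then $M_\infty(W)$ is a maximal Cohen--Macaulay module over the corresponding quotient of $R^\square_\infty$. That quotient has regular generic fibre, on which $M_\infty(W)$ is therefore locally free. Its rank is at most one. This can be checked at automorphic points, where it follows from the choice of $(U,\lambda)$ and multiplicity one for stable packets \cite{Lab}.

Write $M_\infty=M_\infty(W_a)$, and let $R_\infty$ be the corresponding quotient, a power series ring over $\widehat\bigotimes_{v\mid p}R_v$.

\begin{prop}\label{prop:patch}
\begin{enumerate}
\item The ring $R_\infty$ acts faithfully on $M_\infty$, and $R_\infty/\fa=\Runiv$.
\item There is an $R_\infty$-linear isomorphism $M_\infty\cong\Hom_{S_\infty}(M_\infty,S_\infty)$. Consequently $m(\rbar,a)=\dim M_\infty\otimes_{R_\infty}\F$.
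\item The ring $R_\infty/\varpi$, and hence each $R_v/\varpi$, is generically reduced.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By \cite[\S3, Thm.~A.4.1]{BLGG}, $\rbar$ has an automorphic lift on any prescribed local components which are potentially diagonalisable above $p$. By Lemma~\ref{lem:pd}, $M_\infty$ therefore has full support. The ring $R_\infty$ is reduced, so it acts faithfully. It then equals the patched global deformation ring, whose quotient by $\fa$ is $\Runiv$.

(2) We adapt \cite{Man} to $G$. The formula $\theta(g)=g/\det g$ defines an involution of $G$ over $F^+$. Let $h\in G(\mathbb A^\infty_{F^+})$ be the Atkin--Lehner element at the places of level $U_0(\tilde v^c)$, be $\mathrm{diag}(-1,1)$ at $v_1$, and be trivial elsewhere. Then $u\mapsto h^{-1}\theta(u)h$ preserves $U$, and it carries $W_a\otimes\lambda$ to its dual. For $W_a$ this uses $r_i\le p$. For supercuspidal types it uses $\pi_v\circ\theta\cong\pi_v^\vee$ and the irreducibility of the reduction. So
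\[
\langle\phi,\phi'\rangle=\sum_{g\in G(F^+)\backslash G(\mathbb A_{F^+}^\infty)/U}|\Gamma_g|^{-1}\bigl(\phi(g),\phi'(\theta(g)h)\bigr)
\]
is a perfect pairing on $S(W_a)$. The adjoint of $[UxU]$ is $[Uh^{-1}\theta(x)^{-1}hU]$, so the spherical Hecke operators are self-adjoint.

In rank two, adequacy allows Taylor--Wiles primes with distinct Frobenius eigenvalues. Take $h$ to be the Atkin--Lehner element at these primes too. Then $h^{-1}\theta(x)^{-1}h=x$ for diagonal $x$, so the diamond operators and the $U$-operators are self-adjoint. If $\Delta$ is the group of diamond operators, then $\sum_{\gamma\in\Delta}\langle\gamma\phi,\phi'\rangle\gamma^{-1}$ is a perfect $\cO[\Delta]$-bilinear pairing on the module being patched. It is equivariant for the deformation ring. Including these pairings in the patching data gives the isomorphism. Finally, $S(F_a)[\m]$ is dual to $S(F_a)/\m=M_\infty\otimes_{R_\infty}\F$.

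(3) For each $v\mid p$ choose a lattice $W'_v$ whose reduction has $F_{a_{\tilde v}}$ as a subquotient. If some $r_i<p$, take a lattice in a tame type. If every $r_i$ is $p$ and the pair is not exceptional, take a lattice in the Steinberg representation of $\GL_2(k)$. In that case all semistable lifts with weights $\{0,1\}$ are crystalline, so the relevant local ring is the Barsotti--Tate one. If the pair is exceptional, keep $W_{a_{\tilde v}}$.

Tamely potentially Barsotti--Tate lifting rings have generically reduced special fibres \cite{CEGS}, and so do the rings of Lemma~\ref{lem:exc}. Hence $M_\infty(\bigotimes W'_v)/\varpi$ has length at most one at each generic point of its support. The same then holds for its subquotient $M_\infty/\varpi$, whose support is equidimensional of the same dimension. So at each minimal prime of $R_\infty/\varpi$ the module $M_\infty$ is cyclic and faithful, and $R_\infty/\varpi$ has length one.
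\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $Y_\infty\to\Spec R_\infty$ be the fibre product of the base changes of the $Y_v$. By Proposition~\ref{prop:smooth} and Lemma~\ref{lem:exc}, it is a local complete intersection. It is regular in codimension at most two. Indeed, at such a point at most one exceptional factor has $x=y=p=0$, and there $z$ is a unit. By purity for complete intersections \cite[X.3.3--3.4]{SGA2}, \'etale covers of open subsets of $Y_\infty$ extend across closed subsets of codimension at least two. Applying this to double covers shows that a divisor class on $Y_\infty$ is Cartier if its double is.

By Proposition~\ref{prop:patch}(3), each $R_v$ is regular in codimension one. So $Y_v\to\Spec R_v$ is an isomorphism over the generic points of $\Spec R_v/\varpi$. It contracts no divisor. This is clear for exceptional pairs. For the others, a connected component of $Y_v$ has connected regular special fibre. That special fibre is irreducible, and it maps onto the special fibre of a component of $\Spec R_v$. We can therefore identify a regular open subscheme $\Omega$ of $\Spec R_\infty$ with an open subscheme of $Y_\infty$, in such a way that both complements have codimension at least two.

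As $M_\infty$ is maximal Cohen--Macaulay of rank one, its restriction to $\Omega$ is a line bundle, and $M_\infty=\Gamma(\Omega,M_\infty)$. Proposition~\ref{prop:patch}(2) says that $M_\infty\cong\Hom_{R_\infty}(M_\infty,\omega_{R_\infty})$. So the square of this line bundle is $\omega_\Omega$. By the first paragraph it extends to a line bundle $\cL_\infty$ on $Y_\infty$, and
\[
\cL_\infty^2\cong\omega_{Y_\infty},\qquad M_\infty\cong\Gamma(Y_\infty,\cL_\infty).
\]

The closed fibre of $Y_\infty$ is $\prod_vY_{v,0}$. By Propositions~\ref{prop:paving} and~\ref{prop:fibre}, it has geometrically no non-trivial \'etale double cover. By proper base change, a line bundle of order two on $Y_\infty$ becomes trivial after an unramified extension of $\cO$. It then comes from the semilocal ring $\Gamma(Y_\infty,\cO_{Y_\infty})$, and so is trivial. Thus square roots of line bundles on $Y_\infty$ are unique, and the same holds on each $Y_v$.

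Restricting $\cL_\infty$ to a slice of the closed fibre shows that $\omega_{Y_v}$ is a square on $Y_{v,0}$. The obstruction to its being a square on $Y_v$ lies in $H^2(Y_v,\mu_2)=H^2(Y_{v,0},\mu_2)$, so it vanishes. Hence $\cL_v$ exists, and $\cL_\infty\cong\boxtimes_v\cL_v$ by uniqueness. Flat base change, applied one place at a time, gives
\[
M_\infty\cong\Bigl(\widehat\bigotimes_{v\mid p}\Gamma(Y_v,\cL_v)\Bigr)\otimes_{\widehat\bigotimes R_v}R_\infty .
\]
The theorem now follows from Proposition~\ref{prop:patch}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We have $R_v\ne0$ exactly when $a_{\tilde v}\in\WB(\rbar|_{G_{F_{\tilde v}}})$. Now combine Theorem~\ref{thm:C} with Proposition~\ref{prop:count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We use the link between $R=\TT$ theorems and the Cohen--Macaulay property observed in \cite{Sno}. The ring $R_\infty$ is finite over $S_\infty$, and $M_\infty[1/p]$ is invertible over $R_\infty[1/p]$. So $R_\infty[1/p]$ is projective over $S_\infty[1/p]$, and the kernel of $\Runiv=R_\infty/\fa\to\TT_a$ is the $p$-power torsion. By Nakayama's lemma and a comparison of ranks, this kernel vanishes exactly when $R_\infty$ is free over $S_\infty$. That is the case exactly when every $R_v$ is Cohen--Macaulay.

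By Proposition~\ref{prop:count}, $R_v$ is Cohen--Macaulay if the pair at $v$ is not cyclic. If it is cyclic, then $R_v$ is not normal. It is regular in codimension one by Proposition~\ref{prop:patch}(3), so by Serre's criterion it is not Cohen--Macaulay.
\end{proof}

\end{document}
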